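\documentclass[11pt,oneside,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\tA}{\widetilde A}
\newcommand{\bs}{\overline{\sigma}}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\ch}{ch}
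\DeclareMathOperator{\At}{At}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\HH}{HH}

\title[Moduli Spaces on Noncommutative $K3$ Surfaces]{Moduli Spaces on Noncommutative $K3$ Surfaces are Deformations of Hilbert Schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A smooth moduli space $M$ of stable objects in a Calabi-Yau category of dimension two is holomorphic symplectic, so these categories are a potential source of new hyperk\"ahler manifolds. We prove that if $M$ is projective with $b_1=0$ and $b_2\geq5$, then it is deformation equivalent to a Hilbert scheme of points on a $K3$ surface. Both conditions on the Betti numbers are automatic when the category is a noncommutative $K3$ surface. No deformation of the category to an actual surface is assumed. Instead, we construct a $K3$ surface from the Ext sheaf on $M\times M$. As applications, we extend the formulas of G\"ottsche and Katz-Klemm-Vafa to these moduli spaces, and determine the deformation type of fixed components of symplectic group actions.
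\end{abstract}

\maketitle

\section{Introduction}

\subsection{G\"ottsche's Formula on a Noncommutative Surface}

Much of the enumerative geometry of a $K3$ surface $S$ rests on one theorem, due to Mukai, Huybrechts, O'Grady and Yoshioka (see \cite{Yos01}). A $2n$-dimensional moduli space of stable sheaves on $S$, with primitive Mukai vector and generic polarization, is deformation equivalent to $\Hilb^n(S)$. One says that it is of \emph{$K3^{[n]}$-type}. Its Euler characteristic can therefore be read off from G\"ottsche's formula \cite{Got}
\begin{equation}\label{eqn:Got}
\sum_{n=0}^\infty e(\Hilb^n(S))\,\mathsf q^n=\prod_{k=1}^\infty(1-\mathsf q^k)^{-24}.
\end{equation}
The same principle is at work on orbifolds. In \cite{Pie}, Pietromonaco counts curves on the orbifold Kummer surface by deforming moduli spaces of invariant sheaves to invariant Hilbert schemes, whose components are again of this type.

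In this paper we show that the deformation type is forced by Serre duality, even when there is no surface. By a \emph{CY2 category} we mean a smooth and proper dg category $\cD$ over $\C$ whose Serre bimodule is isomorphic to the shift $[2]$. It is a \emph{noncommutative $K3$ surface} if moreover $\HH_*(\cD)$ has the same graded dimension as for a $K3$ surface (compare \cite{MS}).

\begin{defn}\label{defn:moduli}
A \emph{complete moduli space} in $\cD$ is a smooth connected projective variety $M$ with a family $\cU$ of objects $F_x\in\cD$, possibly twisted by a Brauer class on $M$, such that:
\begin{enumerate}
\item $\Ext^{<0}(F_x,F_y)=0$, and $\Hom(F_x,F_y)$ is $\C$ if $x=y$ and zero otherwise.
\item The Kodaira-Spencer maps $T_xM\to\Ext^1(F_x,F_x)$ are isomorphisms.
\end{enumerate}
\end{defn}

Any smooth projective connected component of a moduli space of Bridgeland stable objects is an example. Our main results are the following.

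\begin{thm}\label{thm:Main}
Let $M$ be a complete moduli space of dimension $2n\geq4$ in a CY2 category. If $b_1(M)=0$ and $b_2(M)\geq5$, then $M$ is of $K3^{[n]}$-type.
\end{thm}

\begin{thm}\label{thm:K3}
Every complete moduli space of dimension $2n\geq4$ in a noncommutative $K3$ surface is of $K3^{[n]}$-type.
\end{thm}

Thus no new hyperk\"ahler manifold with $b_2\geq5$ is a complete moduli space in a CY2 category. Neither is any manifold of O'Grady type, or of generalized Kummer type and dimension at least four.

The Hodge numbers of $M$ are determined as well. Shen-Yin \cite{SY} identify them with the perverse Hodge numbers of any Lagrangian fibration on $M$, and these define the Maulik-Toda polynomial of the fibration (see \cite[Sec.\ 4.1]{Pie}). We immediately get the following form of the Katz-Klemm-Vafa formula.

\begin{cor}
For $M$ as in Theorem \ref{thm:Main} or \ref{thm:K3}, $e(M)$ is the coefficient of $\mathsf q^n$ in \eqref{eqn:Got}. The Maulik-Toda polynomial of any Lagrangian fibration on $M$ is the coefficient of $\mathsf q^n$ in
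\[\prod_{k=1}^\infty\frac{1}{(1-\mathsf q^k)^{20}(1+y\mathsf q^k)^2(1+y^{-1}\mathsf q^k)^2}.\]
\end{cor}

\subsection{Fixed Loci of Symplectic Actions}

Let $S$ be a projective $K3$ or Abelian surface. Let a finite group $G$ act on $D^b(S)$ by symplectic autoequivalences, fixing a stability condition in the distinguished component. Then $G$ acts on each smooth projective moduli space $N$ of stable objects with invariant Mukai vector. When the action comes from the surface, as in \cite{Pie}, one can study $N^G$ by the McKay correspondence. In general, Beckmann-Oberdieck relate $N^G$ to moduli spaces in the equivariant category $D^b(S)_G$. They point out that these have unknown type, and might be new hyperk\"ahler manifolds \cite[Sec.\ 1.5]{BO}.

\begin{cor}\label{cor:Fixed}
Every simply connected component of $N^G$ with $b_2\geq5$ is deformation equivalent to a Hilbert scheme of points on a $K3$ surface.
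\end{cor}

\subsection{Earlier Work and the Method of Proof}

The conclusion of Theorem \ref{thm:K3} is known for moduli of stable objects on twisted $K3$ surfaces \cite{Yos06,BM}, and in the Kuznetsov components of cubic fourfolds \cite{BLMNPS} and Gushel-Mukai varieties \cite{PPZ}. In each case the category belongs to an explicit family containing a twisted $K3$ surface. We have no such family, so we deform $M$ together with the sheaf $E$ on $M\times M$ whose fibers are $\Ext^1(F_x,F_y)$.

For moduli spaces on $K3$ surfaces, this sheaf was studied by Markman. The formula for the diagonal \cite{Mar02}, the deformation of $E$ along twistor paths \cite{Mar20}, and the idea of deducing stability from its singularities \cite{Mar16} are his. In Section \ref{sec:Ext} we show that they can be used without knowing the deformation type, because the formula for the diagonal determines both $c_2(\mathcal End\,E)$ and the Fujiki constant.

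In Section \ref{sec:Def} we deform to a Lagrangian fibration. Here we use the recent proofs of the SYZ conjecture \cite{EM,OAa}, of the conjecture that the base is $\PP^n$ \cite{OAb}, and of the absence of multiple fibers in codimension one \cite{Kim,KOS}. Very general Lagrangian fibrations are also the starting point of \cite{B2}, which bounds $b_2$ in high dimensions and finds the deformation type in a special case.

The main step is Section \ref{sec:K3}. On a product of two fibers, $E$ breaks into line bundles. As one fiber moves, these trace out a curve of minimal class in the dual of the other. The fibers are therefore Jacobians, and we show that the curves form a linear system on a $K3$ surface. Conclusions of this last kind were obtained by Markushevich \cite{Mk} and Sawon \cite{Saw}, under hypotheses on the singular fibers.

\begin{rmk}
We do not treat the case $b_1(M)>0$, and we do not prove that the category $\cD$ is itself a deformation of a $K3$ surface.
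\end{rmk}

The results quoted as (A1)--(A7) are stated in Appendix \ref{sec:App}.

\section{The Ext Sheaf}\label{sec:Ext}

\subsection{Preliminaries}

Let $M$ be a complete moduli space of dimension $2n\geq4$, and put $r=2n-2$. Twisted sheaves are regarded as sheaves on gerbes banded by roots of unity, so they have Chern characters in rational cohomology. Subscripts $1,2$ indicate pullback from the factors of a product.

Let $\cK=R\mathcal Hom(\cU_1,\cU_2)$. This is a twisted perfect complex on $M\times M$ with fibers $R\Hom(F_x,F_y)$. By Serre duality, its restriction $\cR$ to the diagonal $\Delta$ has cohomology sheaves $\cO_M,T_M,\cO_M$ in degrees $0,1,2$. Away from $\Delta$ we have $\cK=E[-1]$, where $E$ is a twisted vector bundle of rank $r$. Exchanging the factors takes $E$ to $E^\vee$. We normalize the characteristic classes by
\[\kappa=-\ch(\cK)\,e^{c_1(\cK)/r}=r+\kappa_2+\kappa_3+\cdots,\qquad \sum_k\mathsf c_k=\exp\Big(\sum_{k\geq2}(-1)^{k-1}(k-1)!\,\kappa_k\Big).\]

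Let $p:D=\PP(T_M)\to M$ be the exceptional divisor of the blowup of $\Delta$, and let $\ell\subset p^*T_M$ be the tautological line bundle. The following lemma is due to Markman \cite{Mar02,Mar20} when $\cD$ is the derived category of a surface.

\begin{lemma}\label{lem:Diag}
The Yoneda product is a symplectic form on $M$. The bundle $E$ extends to a twisted vector bundle $V$ on the blowup, with $V|_D\cong\ell^\perp/\ell$. Moreover,
\[\mathsf c_{2n-1}=0,\qquad \mathsf c_{2n}=[\Delta].\]
\end{lemma}

\begin{proof}
Near a point of $\Delta$, represent $\cK$ by a minimal complex $\cO\to\cO^{2n}\to\cO$. The differentials vanish on $\Delta$. Up to sign, their derivatives in a normal direction $\xi\in\Ext^1(F_x,F_x)$ are multiplication by $\xi$. Hence the Yoneda product is alternating, and it is non-degenerate by Serre duality.

On the blowup, we divide both differentials by the equation of $D$ to get a monad $\cO(D)\to\cO^{2n}\to\cO(-D)$. Its cohomology $V$ is the quotient by torsion of the first cohomology sheaf of the pullback of $\cK$, and it restricts to $\ell^\perp/\ell$ on $D$. The torsion is $\cO_D(D)$, and the second cohomology sheaf is $\cO_D$. Since $c_1(V)|_D=0$, the pullback of $\kappa$ is
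\[\ch(V)e^{-c_1(V)/r}+e^D+e^{-D}-2.\]
As $V$ has rank $2n-2$, the classes $\mathsf c_{2n-1}$ and $\mathsf c_{2n}$ pull back to $-D^2c_{2n-3}(V)$ and $-D^2c_{2n-2}(V)$. We have $D|_D=c_1(\ell)$ and $c(V|_D)=p^*c(M)/(1-c_1(\ell)^2)$. The odd Chern classes of $M$ vanish, so the first class is zero. The second pushes forward to $[\Delta]$.
\end{proof}

\subsection{Chern Classes}

The class $\ch(\cK)$ is a sum of components in the spaces
\[H^{a,a+k}(M)\otimes H^{b+k,b}(M).\]
We call $k$ the \emph{weight} and $(a,b)$ the \emph{defect} of such a component. Both are additive under products.

\begin{lemma}\label{lem:Weight}
All components of $\ch(\cK)$ of weight $k>2$ vanish. The sum of the components of weight $2$ is a decomposable tensor in $H^*(M)\otimes H^*(M)$.
\end{lemma}

\begin{proof}
We have $\ch(\cK)=\tr\exp(\At_1+\At_2)$, where $\At_i$ is the part of the Atiyah class along the $i$-th factor. By functoriality, $\At_2$ is induced by the Atiyah class of $\cU$. The rule $\varphi\mapsto\tr(\At_1^a\circ\varphi)/a!$ defines a morphism
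\[\cR\to R\Gamma(M,\Omega^a_M)[a]\otimes\cO_M=\bigoplus_kH^{a,a+k}(M)\otimes\cO_M[-k].\]
The component of $\ch(\cK)$ in $H^{a,a+k}\otimes H^{j,j-k}$ is the image of $\At(\cU)^j/j!\in\mathbb H^j(\cR\otimes\Omega_M^j)$ under the $k$-th summand of this morphism. But $\Hom(\cR,\cO_M[-k])$ is zero for $k>2$ and one-dimensional for $k=2$.
\end{proof}

\begin{prop}\label{prop:Chern}
Suppose that $b_1(M)=0$. Then $M$ is hyperk\"ahler, and for a positive rational multiple $q$ of its Beauville-Bogomolov form we have
\begin{equation}\label{eqn:Fujiki}
\int_Me^\gamma=\frac{(q(\gamma)/2)^n}{n!}\qquad\text{for all }\gamma\in H^2(M),
\end{equation}
\begin{equation}\label{eqn:kappa}
\kappa_2=u\otimes1+1\otimes u-\mathsf Q,\qquad \mathsf Q=\pm q^{-1},\qquad 2u=\Delta^*\mathsf Q-c_2(M).
\end{equation}
Here $q^{-1}\in H^2(M)\otimes H^2(M)$ is the tensor dual to $q$.
\end{prop}

\begin{proof}
Since $H^1(M)=0$, the class $c_1(\cK)$ is a sum of pullbacks of $(1,1)$-classes. So Lemma \ref{lem:Weight} holds for $\kappa$ as well. Write its weight $2$ part as $\sum_{i,j\geq1}t_i\otimes s_j$, with $t_i\in H^{i-1,i+1}$ and $s_j\in H^{j+1,j-1}$.

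The correspondence $\mathsf c_{2n}=[\Delta]$ acts as the identity. Hence $H^{*,0}(M)$ is generated by the holomorphic forms which occur as second factors in $\kappa$. In positive degree, these are multiples of $s_1$. So $H^{*,0}(M)$ is generated by the symplectic form, and $M$ is hyperk\"ahler by (A1).

By symmetry, we can write $\kappa_2=u\otimes1+1\otimes u-\mathsf Q$ with $\mathsf Q\in H^2\otimes H^2$. Restriction to $\Delta$ gives $2u-\Delta^*\mathsf Q=\ch_2(T_M)=-c_2(M)$. Let $\mathsf Q^+=-t_1\otimes s_1$ and $\mathsf Q^0$ be the parts of $\mathsf Q$ of weights $2$ and $0$. The only components of $\kappa-r$ with defect at most $(1,1)$ are
\[-\mathsf Q^+,\quad t_1\otimes s_2,\quad t_2\otimes s_1,\quad t_2\otimes s_2,\quad -\mathsf Q^0,\]
and a class in $H^{1,2}\otimes H^{2,1}$. The last has odd weight and defect $(1,1)$, so it does not contribute to any of the following three computations.
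\begin{enumerate}
\item The component of $\mathsf c_{2n}$ of defect $(0,0)$ is $(\mathsf Q^+)^n/n!$. In particular, $t_1^n\neq0$.
\item The component of $\mathsf c_{2n-1}$ of defect $(0,1)$ is a non-zero multiple of $t_1^{n-1}\otimes s_1^{n-2}s_2$. Therefore $s_1^{n-2}s_2=0$.
\item The component of $\mathsf c_{2n}$ of defect $(1,1)$ is $(\mathsf Q^+)^{n-1}\mathsf Q^0/(n-1)!$, because every other term has second factor $s_1^{n-2}s_2$.
\end{enumerate}
Let $q_0$ be the Beauville-Bogomolov form, so that $\int e^\gamma=C(q_0(\gamma)/2)^n/n!$ with $C>0$. Choose a symplectic form $\sigma$ with $q_0(\sigma,\bs)=1$, and write $\mathsf Q^+=c\,\bs\otimes\sigma$. For $\gamma,\gamma'\in H^{1,1}$ we have
\[\int(\sigma\bs)^n=C\,n!,\qquad\int(\sigma\bs)^{n-1}\gamma\gamma'=C\,(n-1)!\,q_0(\gamma,\gamma').\]
Applying $[\Delta]$ to $\sigma^n$ and using (1), we find $c^nC=1$. Next apply $[\Delta]$ to $\sigma^{n-1}\gamma$ and use (3). Multiplication by $\sigma^{n-1}$ is injective on $H^{1,1}$, so $c^{n-1}C\,\mathsf Q^0$ is the tensor dual to $q_0|_{H^{1,1}}$. As $\mathsf Q$ is rational, it follows that $\mathsf Q=c\,q_0^{-1}$ with $c\in\Q$. We take $q=q_0/|c|$.
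\end{proof}

The sign in \eqref{eqn:kappa} will not matter. Note that $\kappa_2$ remains of type $(2,2)$ on $X\times X$ for every deformation $X$ of $M$.

\subsection{Stability}

\begin{prop}\label{prop:Stable}
If $b_1(M)=0$, then the reflexive extension of $E$ to $M\times M$ is slope stable with respect to $\omega_1+\omega_2$, for every K\"ahler class $\omega$ on $M$.
\end{prop}

\begin{proof}
A saturated subsheaf of rank $0<k<r$ determines a saturated subsheaf $F\subset V$. Write
\[c_1(F)-\tfrac krc_1(V)=\xi\otimes1+1\otimes\xi'+mD.\]
We must show that $(\xi+\xi')\omega^{2n-1}<0$. We have $\det F|_D=p^*L\otimes\ell^m$ with $c_1(L)=\xi+\xi'$. Since $F$ is a subbundle at the generic point of $D$, we get a non-zero map
\[L\to p_*\big(\Lambda^k(\ell^\perp/\ell)\otimes\ell^{-m}\big).\]
The target is associated to $T_M$ by a representation of $\operatorname{Sp}_{2n}(\C)$. The Ricci-flat metric in the class $\omega$ makes it Hermite-Einstein of slope zero. Thus $\deg L\leq0$, and equality forces the image of $L$ to be a parallel line subbundle.

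The holonomy group is Zariski dense in $\operatorname{Sp}_{2n}(\C)$. So in the case of equality, $F$ would define an $\operatorname{Sp}_{2n}(\C)$-invariant subbundle of $\ell^\perp/\ell$ of rank $k$ on a general fiber of $p$. This is impossible, because the stabilizer of a line $\ell$ acts irreducibly on $\ell^\perp/\ell$.
\end{proof}

\section{Deformation to a Lagrangian Fibration}\label{sec:Def}

In this section and the next, $M$ satisfies the hypotheses of Theorem \ref{thm:Main}.

\subsection{The Fibration}

Since $b_2\geq5$, Meyer's theorem gives a primitive isotropic class in $H^2(M,\Z)$. By (A2), this class generates the Picard group of some deformation of $M$. On that deformation every curve class has constant sign on the positive cone, so the K\"ahler cone is the whole positive cone. One generator of the Picard group is then nef, and it defines a Lagrangian fibration by (A3).

By (A4), the fibration deforms with its class. We choose a second rational class, not orthogonal to the first, whose Hodge locus meets this local deformation space. A very general point of that locus gives a projective hyperk\"ahler manifold $X$ of Picard rank two, with a Lagrangian fibration
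\[\pi:X\to B=\PP^n.\]
The transcendental part $T(X)\subset H^2(X,\Q)$ has dimension at least three, and its Hodge group is the full special orthogonal group.

Let $f=\pi^*c_1(\cO(1))$, let $h$ be an ample class, and write $A_t=\pi^{-1}(t)$. From now on, $\sigma$ denotes the symplectic form on $X$. Polarizing the Fujiki relations and using $q(f)=0$, we get for all $\gamma\in H^2(X)$
\begin{equation}\label{eqn:Polar}
\begin{gathered}
\int\gamma h^{n-1}f^n=n!\,q(\gamma,f)q(h,f)^{n-1},\qquad\int uh^{n-2}f^n=0,\\
\int\gamma\sigma h^{n-1}f^{n-1}=(n-1)!\,q(\gamma,\sigma)q(h,f)^{n-1}.
\end{gathered}
\end{equation}

Let $D\subset B$ be a prime divisor. The class of a component of $\pi^{-1}(D)$ is orthogonal to $f$, hence proportional to $f$. So a multiple of this component is pulled back from $B$, and $\pi^{-1}(D)$ is irreducible. By (A4), $\pi^*D$ is also reduced.

Let $R$ be the strict henselization of $B$ along $D$, with uniformizer $z$. Then $X_R$ has a section, so its generic fiber is an Abelian variety. Choose $R'=R[y]/(y^e-z)$ over which it has semi-Abelian reduction. Let $\mathcal N$ be the N\'eron model over $R'$, and let $\mathfrak g$ be its Lie algebra.

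\begin{lemma}\label{lem:Inertia}
A generator of the inertia group $\mu_e$ acts on $\mathfrak g/y\mathfrak g$ with eigenvalues $\lambda,1,\ldots,1$, where $\lambda\neq-1$.
\end{lemma}

\begin{proof}
Complete $z$ to local coordinates $z,x_2,\ldots,x_n$ on $B$. Contraction with $\sigma$ identifies invariant vertical vector fields with $1$-forms on the base. Under this identification,
\[\langle dz,dx_2,\ldots,dx_n\rangle_{R'}\subset\mathfrak g\subset\langle dy,dx_2,\ldots,dx_n\rangle_{R'}.\]
For the first inclusion, Hamiltonian vector fields are regular on the smooth locus of $\pi$, and the base change of this locus maps to $\mathcal N$. For the second, $\sigma$ pulls back to a regular form on $\mathcal N$ because $X$ is proper. Therefore $\mathfrak g=\langle y^jdy,dx_2,\ldots,dx_n\rangle$ for some $0\leq j<e$. The automorphism $y\mapsto\zeta y$ has eigenvalues $\zeta^{j+1},1,\ldots,1$.

Suppose that $\lambda=-1$, so that $j+1=e/2$. The identity component of the special fiber of $\mathcal N$ defines a divisorial valuation $\nu'$, along which $\sigma^n$ vanishes to order $j$. The group $\mu_e$ acts on this component through a quotient of order exactly two, because automorphisms of a semi-Abelian variety are detected on its Lie algebra. So $\nu'$ has ramification index $e/2$ over the divisorial valuation $\nu$ of $X$ below it, and $\nu(z)=2$. If $a$ is the discrepancy of $\nu$, then
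\[j=\tfrac e2\,a+\tfrac e2-1,\]
which gives $a=0$. As $X$ is smooth, $\nu$ is the valuation of a prime divisor on $X$. This divisor has multiplicity two in $\pi^*D$, a contradiction.
\end{proof}

For larger $b_2$, results of the following kind are proved in \cite{vGV,Var}. The use of Hodge groups in the proof comes from \cite{vGV}.

\begin{prop}\label{prop:Simple}
The fibration $\pi$ has maximal variation, and its geometric generic fiber is a simple Abelian variety.
\end{prop}

\begin{proof}
By (A4) and the global invariant cycle theorem, the monodromy invariants in $H^2(A_t,\Q)$ form a line. We will also use that any non-trivial connected cover of $\PP^n$ is branched along a divisor.

Suppose that $\pi$ is isotrivial with fiber $A$. The monodromy group is then finite. It acts irreducibly on $H^{1,0}(A)$, since the invariant Hermitian form is unique up to scale. As $n\geq2$, some inertia group acts non-trivially, and by Lemma \ref{lem:Inertia} it contains an element whose trace is not real. So $H^{1,0}(A)$ and $H^{0,1}(A)$ are non-isomorphic irreducible representations. The Hodge group of $A$ commutes with the monodromy, and is therefore a torus.

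There is a dominant map $B'\times A\dashrightarrow X$, with $B'$ smooth, projective and generically finite over $B$. The pullback of $\sigma$ has non-zero mixed K\"unneth component, so $T(X)$ embeds in $H^1(B')\otimes H^1(A)$. Under the Hodge group of $B'\times A$, the representation $T(X)_\C$ is irreducible and $H^1(A,\C)$ is a sum of characters. Hence $T(X)_\C$ is a constituent of $H^1(B',\C)$ twisted by a character. It then has at most two Hodge types, whereas it has three. So $\pi$ is not isotrivial, and it has maximal variation by (A4).

The monodromy permutes the isotypic factors of the geometric generic fiber. It does so transitively, since each orbit gives an invariant class in $H^2$. If there were several factors, some inertia group would permute them non-trivially. For sufficiently divisible $e$, its generator would then permute non-zero direct summands of $\mathfrak g/y\mathfrak g$ in a cycle of length $k\geq2$. Its eigenvalues would include a coset of $\mu_k$, which Lemma \ref{lem:Inertia} forbids.

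So on a finite cover of an open subset of $B$, the variation $R^1\pi_*\Q$ is an orthogonal sum of mutually isomorphic simple variations $V_1,\ldots,V_k$. The form $\sigma$ identifies $T_B$ with $\bigoplus V_i^{1,0}$. The derivative of the period map is then a symmetric cubic form by (A4). It vanishes when its last two arguments lie in different summands, and by symmetry it vanishes when any two do. If $k\geq2$, the periods of $V_2$ are therefore stationary along $V_1^{1,0}$. The same is then true of every $V_i$, contradicting maximal variation.
\end{proof}

\subsection{The Sheaf}

The passage from stability on the total space to semistability on Lagrangian fibers is modeled on O'Grady's work on modular sheaves \cite{OG}.

\begin{prop}\label{prop:Sheaf}
There is a class $w\in H^2(X,\mu_r)$ and a $(-w,w)$-twisted vector bundle on $X\times X-\Delta$, again denoted $E$, with the following properties. It has rank $r$, trivial determinant, and $\ch_2(E)=\kappa_2$ as in \eqref{eqn:kappa}. For general $s,t\in B$, its restriction to $A_s\times A_t$ is semistable with respect to $h_1+h_2$.
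\end{prop}

\begin{proof}
For $\delta>0$, put $\omega=f+\delta h$ and $\Omega_\delta=\omega_1+\omega_2$. Fix a small irrational number $\epsilon>0$. No non-zero class in $\Pic(X)$ is orthogonal to $f+\epsilon h$. By (A5) and Propositions \ref{prop:Chern} and \ref{prop:Stable}, the sheaf $\mathcal End\,E$ on $M\times M$ deforms to an $\Omega_\epsilon$-polystable reflexive sheaf of algebras $\cA$ on $X\times X$. It is Azumaya away from $\Delta$, with $c_1(\cA)=0$ and $\ch_2(\cA)=2r\kappa_2$.

Away from $\Delta$, write $\cA=\mathcal End\,E$ on the gerbe of lifts to $\operatorname{SL}_r$. The class of this gerbe lies in $H^2(X,\mu_r)^{\oplus2}$, since $X$ is simply connected and $\Delta$ has codimension at least four. It has the form $(-w,w)$, because this holds on $M$ by Serre duality.

We claim that $\cA$ is $\Omega_\delta$-semistable for all $0<\delta\leq\epsilon$. For $\delta$ in a compact interval, the first Chern classes of subsheaves of non-negative slope form a finite set. Indeed, after embedding $\cA$ in a sum of copies of a line bundle, they correspond to effective divisors of bounded degree. So if the claim fails, there are $0<\delta\leq\epsilon$ and a saturated $F\subset\cA$ such that $\cA$ is $\Omega_\delta$-semistable, $F$ has slope zero at $\delta$, and $F$ has positive slope at some smaller parameter.

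Write $c_1(F)=\xi\otimes1+1\otimes\xi'$. The Bogomolov inequalities \cite{BaS} for $F$ and $\cA/F$ bound $-c_1(F)^2\Omega_\delta^{4n-2}$ by a constant times $-\kappa_2\Omega_\delta^{4n-2}$. The latter number is a constant times $q(\omega)^{2n-1}$. Differentiating \eqref{eqn:Fujiki} twice, and using $c_1(F)\Omega_\delta^{4n-1}=0$, we see that the former is a positive constant times $q(\omega)^{2n-1}(\|\xi\|^2+\|\xi'\|^2)$. Here
\[\|\xi\|^2=\frac{2q(\xi,\omega)^2}{q(\omega)}-q(\xi)\]
is positive definite on real $(1,1)$-classes. Thus $\|\xi\|^2$ and $\|\xi'\|^2$ are at most a constant $C$, independent of $\delta$ and $\epsilon$. By the Cauchy-Schwarz inequality,
\[q(\xi,f)^2\leq\|\xi\|^2\|f\|^2\leq C\epsilon\,q(h,f).\]
If $\epsilon$ was chosen small enough, this forces the integral class $\xi$ to be orthogonal to $f$. So $\xi=af$, and likewise $\xi'=a'f$. The slope of $F$ then has the sign of $a+a'$ for every parameter. This contradiction proves the claim.

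As $\delta\to0$, the leading term of $\Omega_\delta^{4n-1}$ is a positive multiple of $f_1^nf_2^n(h_1+h_2)^{2n-1}$. A destabilizing subsheaf on the generic fiber of $\pi\times\pi$ would therefore extend to a subsheaf destabilizing $\cA$ for small $\delta$. So $\cA$, and hence $E$, is semistable on a general fiber.
\end{proof}

\section{Construction of the $K3$ Surface}\label{sec:K3}

\subsection{Spectral Pairs}

On a smooth fiber $A$, the class $w$ is an alternating form on $H_1(A,\Z)$ with values in $\mu_r$. A maximal isotropic subgroup has finite index $\rho$. It defines an isogeny $\tA\to A$ with kernel $G$ of order $\rho$, which kills $w$. We choose this isogeny and a trivialization of the gerbe over the algebraic closure of $\C(B)$.

For general $(s,t)$, the pullback of $E$ to $\tA_s\times\tA_t$ is a semistable vector bundle with $c_1=0$. By \eqref{eqn:kappa} and \eqref{eqn:Polar}, it has $\ch_2\cdot(h_1+h_2)^{2n-2}=0$. By (A6), it has a filtration with quotients
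\[P_i\boxtimes Q_i,\qquad P_i\in\Pic^0(\tA_s),\quad Q_i\in\Pic^0(\tA_t),\qquad i=1,\ldots,r.\]
We call $(P_i,Q_i)$ the \emph{spectral pairs}. They are algebraic functions of $(s,t)$. We say that $P_i$ \emph{moves} if it depends on $t$, and that $Q_i$ \emph{moves} if it depends on $s$.

The projectivization of this bundle descends to $A_s\times A_t$. So translation by $g\in G$ on either factor changes the bundle by a flat line bundle, whose character is $w(g,\cdot)^{\pm1}$. By maximality, these characters embed $G$ in $\Pic^0(\tA)$. Translations fix $\Pic^0$, so the multiset of spectral pairs is invariant under a free action of $G\times G$. In particular,
\begin{equation}\label{eqn:rho}
\rho^2\leq r.
\end{equation}

\begin{lemma}\label{lem:Move}
There is a spectral pair in which both $P_i$ and $Q_i$ move.
\end{lemma}

\begin{proof}
Represent $f$ by the pullback of a K\"ahler form on $B$, and $h$ by a K\"ahler form on $X$. Consider the form
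\[\eta=\sigma_1\bs_2(f_1f_2h_1h_2)^{n-1}\]
on $X\times X$. By \eqref{eqn:kappa} and \eqref{eqn:Polar}, we have $\int\kappa_2\eta\neq0$.

We first show that $\int_Y\eta=0$ for any irreducible $Y\subset X\times X$ of codimension two whose image $Y'$ is a proper subset of $B\times B$. By (A4), $\pi$ is equidimensional and $\sigma$ vanishes on every subvariety of a fiber. There are three cases.
\begin{enumerate}
\item Suppose $Y'$ has codimension two. Then $(f_1f_2)^{n-1}$ comes from a form of top degree on $Y'$. Since $\sigma_1$ vanishes on the fibers, $\eta|_Y=0$.
\item Suppose $Y'$ is the pullback of a divisor from one factor. For the same reason, $\sigma_1f_1^{n-1}$ or $\bs_2f_2^{n-1}$ vanishes on $Y$.
\item Suppose $Y'$ is a divisor dominating both factors. For very general $(s,t)\in Y'$, both $A_s$ and $A_t$ are simple. They are not isogenous, because $\pi$ has maximal variation and $s$ varies in dimension $n-1\geq1$ when $t$ is fixed. Hence $\Pic(A_s\times A_t)=\Pic(A_s)\times\Pic(A_t)$. After a generically finite base change of $Y'$ and resolution, the divisor $Y$ in the family over $Y'$ is thus equivalent to $a+b+v$. Here $a$ and $b$ are pulled back from smooth projective models of the families $\{A_s\}$ and $\{A_t\}$, and $v$ does not dominate $Y'$. The term $v$ contributes zero by (1). The form $a\sigma_1(h_1f_1f_2)^{n-1}$ has holomorphic degree $3n$ and comes from a variety of dimension $3n-1$, so it vanishes. The conjugate argument applies to $b$.
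\end{enumerate}

Now make a generically finite base change $B''\to B\times B$ over which the filtration is defined. Take smooth projective models $W_1,W_2$ of the families $\{\tA_s\},\{\tA_t\}$ over $B''$, and a model $W$ of their fiber product, such that all the natural maps are morphisms. Extend $P_i$ and $Q_i$ to divisor classes $a_i$ on $W_1$ and $b_i$ on $W_2$. By the localization sequence for Chow groups, the pullback of $\kappa_2$ to $W$ is $\frac12\sum(a_i+b_i)^2$ plus a cycle which does not dominate $B\times B$. That cycle pairs to zero with $\eta$, by what we have just shown.

The form $a_i^2\sigma_1(h_1f_1f_2)^{n-1}$ has holomorphic degree $3n+1>\dim W_1$. So $a_i^2\eta=0$, and similarly $b_i^2\eta=0$. Hence $\int_Wa_ib_i\eta\neq0$ for some $i$.

If $P_i$ does not move, we may choose $a_i$ to be pulled back from a generically finite cover of the first copy of $X$. Then $a_i\sigma_1(h_1f_1)^{n-1}$ vanishes, having holomorphic degree $2n+1$. The same argument applies to $Q_i$. So both move for some $i$.
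\end{proof}

\subsection{The Fibers are Jacobians}

Fix a very general $t\in B$, and write $A=A_t$. The multiset $\{Q_i\}$ is determined by the restriction of $E$ to $\{x\}\times\tA$, for any $x\in A_s$. It therefore depends only on the general point $s\in B$. As $s$ varies, we get an effective cycle
\[\Sigma\subset B\times\Pic^0(\tA)\]
whose components dominate $B$, with total degree $r$.

\begin{prop}\label{prop:Jac}
We have $\rho=1$, and $\theta=h|_A/q(h,f)$ is a principal polarization. Exactly one component $\Sigma^\circ$ of $\Sigma$ has non-constant projection to $\Pic^0(A)$, and it has multiplicity one. Its image is a smooth curve $C$ of genus $n$, which induces an isomorphism $\operatorname{Jac}(C)\cong\Pic^0(A)$. The general fiber of $\Sigma^\circ\to C$ is a hyperplane in $B$.
\end{prop}

\begin{proof}
By \eqref{eqn:Polar}, the rational ample class $\theta$ satisfies $\int_A\theta^n=n!$. Let $l\subset B$ be a general line. Let $\Gamma_l$ be the pushforward of $\Sigma|_l$ to $\Pic^0(\tA)$, and denote its class by
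\[\gamma\in H_2(\Pic^0(\tA),\Z)=H^2(\tA,\Z).\]
By Bertini's theorem, each component of $\Sigma$ restricts to an irreducible curve over $l$. If the component has non-constant projection to $\Pic^0(\tA)$, so does this curve, since any two points of $B$ lie on a line. Thus $\Gamma_l\neq0$ by Lemma \ref{lem:Move}. As $\tA$ is simple, $\gamma$ is ample. We claim that
\begin{equation}\label{eqn:Degree}
\int_{\tA}\gamma\,\theta^{n-1}\leq\int_{\tA}\theta^n.
\end{equation}

Choose a smooth projective curve $T\to X$ mapping onto $l$, with degree $d$ say. Since $t\notin l$ and $\Br(T)=0$, the pullback of $\PP(E)$ to $T\times\tA$ is the projectivization of a vector bundle $E_T$. We choose $E_T$ to agree with $E$ on the fibers over $T$, so $c_1(E_T)$ comes from $T$ and $\ch_2(E_T)=\kappa_2$. After enlarging $T$, the filtration is defined on the generic fiber, and the $Q_i$ become morphisms $T\to\Pic^0(\tA)$.

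Saturating the filtration, we get quotients $\mathcal L_i\otimes I_{Z_i}$ with $Z_i$ of codimension at least two. Up to a line bundle from $T$, the line bundle $\mathcal L_i$ is the pullback of the Poincar\'e bundle by $Q_i$. So $\frac12c_1(\mathcal L_i)^2=-[\mathrm{pt}]\otimes Q_{i*}[T]$, and
\[-\int_{T\times\tA}\kappa_2\,\theta^{n-1}=d\int_{\tA}\gamma\,\theta^{n-1}+\sum_i\int_{Z_i}\theta^{n-1}\geq d\int_{\tA}\gamma\,\theta^{n-1}.\]
By \eqref{eqn:kappa} and \eqref{eqn:Polar}, the lefthand side is $\pm\rho\,n!\,(f\cdot T)=\pm d\int_{\tA}\theta^n$. This proves \eqref{eqn:Degree}.

We apply the inequality of arithmetic and geometric means to the eigenvalues of the Hermitian form $\gamma$ relative to $\theta$. It gives
\begin{equation}\label{eqn:AMGM}
\frac1{n!}\int_{\tA}\gamma^n\leq\rho,\qquad\text{with equality only if }\gamma=\theta.
\end{equation}
The cycle $\Gamma_l$ is invariant under $G$, so it is the pullback of a cycle on $\Pic^0(\tA)/G$. The dual of this quotient is a cover of $\tA$ of degree $\rho$, on which the class of the descended cycle is the pullback of $\gamma/\rho$. This class is integral and ample, so \eqref{eqn:AMGM} gives $1\leq\rho^{2-n}$. Hence $\rho=1$ if $n\geq3$. If $n=2$, then $r=2$, and $\rho=1$ by \eqref{eqn:rho}.

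As $\gamma$ is integral and ample, equality now holds in \eqref{eqn:AMGM}. So $\gamma=\theta$ is a principal polarization, and $\Gamma_l$ has minimal class. By the Matsusaka-Ran criterion (A6), $\Gamma_l$ is a smooth Abel-Jacobi curve with multiplicity one. It follows that $\Sigma^\circ$ is unique, that it has multiplicity one, and that $\Sigma^\circ|_l\to\Gamma_l$ is birational.

By the Torelli theorem, the Abel-Jacobi curves in $\Pic^0(A)$ are parameterized by finitely many copies of $\Pic^0(A)$. The Grassmannian of lines is rational, so $C=\Gamma_l$ does not depend on $l$. Thus $\Sigma^\circ$ is a divisor in $B\times C$. Its general fiber over $C$ meets a general line once, and is therefore a hyperplane.
\end{proof}

The same statements hold with the two factors exchanged.

\subsection{The Surface}

Let $B^\circ\subset B$ be a sufficiently small dense open subset. Let $J_1,J_2\to B^\circ$ be the coarse moduli spaces of line bundles with $c_1=0$ on the fibers of $\pi$, twisted by $-w$ and $w$ respectively. They are torsors under $\Pic^0(X/B^\circ)$. The spectral pairs are points of $J_1\times J_2$, independently of any trivialization of the gerbes. By their uniqueness, the curves of Proposition \ref{prop:Jac} descend to smooth families
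\[\cC_1\subset J_1,\qquad\cC_2\subset J_2\]
over $B^\circ$.

Let $Z\subset\cC_1\times\cC_2$ be the closure of the set of spectral pairs in which both members move. The moving $Q_i$ form one irreducible family of multiplicity one, so each has a unique partner $P_i$. This partner moves, by Lemma \ref{lem:Move} and irreducibility. Thus $Z$ is irreducible of dimension $2n$. It dominates both $\cC_i$, and its general fiber over either is birational to a hyperplane in $B$.

\begin{prop}\label{prop:Surface}
There is a projective $K3$ surface $S$ with a base point free line bundle $L$, such that $L^2=2n-2$, $B=|L|$, and $\cC_1$ is the restriction of the universal curve to $B^\circ$. There is also a rational map $\cC_2\dashrightarrow S$, birational to a $\PP^{n-1}$-bundle associated to a vector bundle, such that $Z$ is birational to $\cC_1\times_S\cC_2$.
\end{prop}

\begin{proof}
We first find a non-zero holomorphic $2$-form on a smooth projective model of $\cC_1$. The generic fibers of $X$ and $J_1$ are torsors under the same Abelian variety. Their quotients by its $m$-torsion are therefore isomorphic for suitable $m$. Translations by torsion sections preserve $\sigma$, since they are locally given by closed $1$-forms on $B$. So $\sigma$ descends to the quotient. Being a multiple of a trace, it is holomorphic on any smooth projective model. It pulls back to a symplectic form on $J_1$ with the same property. Since $\dim\cC_1=n+1>n$, the restriction to $\cC_1$ is non-zero.

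Let $\cC_1\dashrightarrow S$ be the maximal rationally connected fibration \cite[IV.5]{Kol}, with $S$ smooth and projective. The $2$-form descends to $S$, so $\dim S\geq2$. On the other hand, the fibers of $Z\to\cC_2$ project to rational sections of $\cC_1\to B$ over hyperplanes. These are rational varieties of dimension $n-1$ which cover $\cC_1$. Hence $S$ is a surface with $p_g>0$, and these sections are the general fibers of $\cC_1\dashrightarrow S$.

Assigning to a fiber its hyperplane defines a rational map $\varphi:S\dashrightarrow B^\vee$. We blow up $S$ so that $\varphi$ is a morphism, and put $L=\varphi^*\cO(1)$. Then $\cC_1$ is birational, over both $S$ and $B$, to the projective bundle
\[I=\{(x,s)\in S\times B\mid s\in\varphi(x)\}.\]
By Bertini's theorem the general curve $I_s$ is smooth, so it is isomorphic to the fiber $C$ of $\cC_1$. These curves have $n$ moduli, so $\varphi(S)$ spans $B^\vee$. Thus $h^0(L|_C)\geq n$.

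We have $K_C=(L+K_S)|_C$, and $K_S|_C$ is effective. But $C$ has genus $n$ and $|K_C|$ is base point free. This forces $K_S\cdot L=0$ and $L^2=2n-2$. Since $L$ is nef and $K_S$ is effective, $L$ descends to the minimal model of $S$, and we replace $S$ by this model. The Hodge index theorem shows that $K_S$ is numerically trivial, hence trivial. The surface is not Abelian, since the Jacobians of the curves $I_s$ are simple and vary in moduli. So $S$ is a $K3$ surface, and $B=|L|$ because $h^0(L)=n+1$.

The same argument applies to $\cC_2$. Both projections from $Z$ have rational general fibers, so $Z$, $\cC_1$ and $\cC_2$ have the same maximal rationally connected quotient. Hence $Z$ lies generically in $\cC_1\times_S\cC_2$, and both have dimension $2n$.
\end{proof}

Let $\beta_i\in\Br(\cC_i)$ be the obstruction to the existence of a universal twisted line bundle, restricted from $J_i$.

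\begin{lemma}\label{lem:Brauer}
The class $\beta_1$ is the pullback of a class $\beta\in\Br(S)$.
\end{lemma}

\begin{proof}
Over the generic point of $Z$, the spectral pair $(P,Q)$ has multiplicity one. There are no extensions between distinct elements of $\Pic^0$, so $P\boxtimes Q$ is a canonical direct summand of $E$. It is therefore defined over $\C(Z)$, and $\beta_1+\beta_2=0$ in $\Br(\C(Z))$. Restricting to a general rational section of $\cC_2\dashrightarrow S$, we see that $\beta_1$ is the pullback of some $\beta\in\Br(\C(S))$.

The preimage in $I$ of a curve of positive $L$-degree dominates $B$, so $\beta_1$ is unramified along it. As $I\to S$ is a projective bundle, $\beta$ is unramified along all such curves. The remaining curves are smooth and rational, and they form ADE trees. The residue of $\beta$ along a ramification curve is a cyclic cover, branched only where this curve meets other ramification curves. If the ramification divisor were non-empty, one of its components would meet the others in at most one point. But $\mathbb A^1$ has no non-trivial \'etale cover. So $\beta$ is unramified, and lies in $\Br(S)$ by purity.
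\end{proof}

\section{Proofs of the Main Results}

\subsection{Proof of Theorem \ref{thm:Main}}

Let $x\in A_s$ for general $s$, and let $C_s\subset S$ be the corresponding curve. By Lemma \ref{lem:Brauer}, the universal object over $X\times_B\cC_1$ restricts to a $\beta$-twisted line bundle on $\{x\}\times C_s$. This defines a map from $A_s$ to a component of the $\beta$-twisted Picard scheme of $C_s$. Up to translation, it is dual to the isomorphism $\operatorname{Jac}(C_s)\to\Pic^0(A_s)$, so it is an isomorphism.

We regard these line bundles as stable twisted sheaves on $S$. Their Mukai vector $v$ has rank zero, first Chern class $L$ and square $2n-2$. Let $N$ be the moduli space of semistable twisted sheaves of class $v$, for a generic choice of polarization and twisting parameter. By (A7) it is irreducible of dimension $2n$, so we have constructed a birational map $X\dashrightarrow N$.

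Let $N'\to N$ be a projective $\Q$-factorial terminalization. By (A7), $N'$ is smooth and isomorphic to $X$ in codimension one. So it has Picard rank two. But $N$ has Picard rank at least two, since it is projective and has the support morphism to $|L|$. Hence $N'\to N$ contracts no curve, and is an isomorphism.

Thus $N$ is smooth. By (A7), $v$ is primitive and $N$ is of $K3^{[n]}$-type. By (A2), so is $X$, and therefore so is $M$. \qed

\subsection{Proof of Theorem \ref{thm:K3}}

We must check the two conditions on the Betti numbers. Pull $\cU$ back to a Brauer-Severi variety $P\to M$ on which it can be untwisted. This does not change $\Ext^*(\cU,\cU)=\mathbb H^*(M,\cR)$. By the K\"unneth formula,
\[\ch(\cU)\in\bigoplus_k\HH_k(\cD)\otimes\HH_{-k}(P).\]
The pullback of $\cK$ is obtained from $\cU^\vee\boxtimes\cU$ by applying the Hom functor of $\cD$. So its Chern character is the contraction of $\ch(\cU^\vee)$ and $\ch(\cU)$ under the pairing $\HH_*(\cD^{\mathrm{op}})\otimes\HH_*(\cD)\to\C$. Under the Hochschild-Kostant-Rosenberg isomorphism, the grading of $\HH_*(P)$ is the weight, up to sign.

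Since $\HH_*(\cD)$ is even, $\ch(\cK)$ has no K\"unneth components of odd degree. By Lemma \ref{lem:Diag}, neither does $[\Delta]$. Hence $b_1(M)=0$.

By Proposition \ref{prop:Chern}, the parts of $\ch(\cK)$ of weights $2$ and $-2$ are non-zero. So $\ch(\cU)$ has non-zero components along both $\HH_2(\cD)$ and $\HH_{-2}(\cD)$. The Calabi-Yau condition makes $\HH_*(\cD)$ a free $\HH^*(\cD)$-module of rank one. Its generator $\tau$ spans one of these two extreme degrees. In particular, $\dim\HH^2(\cD)=22$.

Suppose that $\xi\in\HH^2(\cD)$ acts by zero on $\cU$. Then $\xi\cap\ch(\cU)=0$, because this class is the trace of the induced element of $\Ext^2(\cU,\cU)$. The coefficient of $\tau$ in $\ch(\cU)$ is non-zero, so $\xi\cap\tau=0$, and $\xi=0$. Therefore
\[22\leq\dim\mathbb H^2(M,\cR)\leq h^2(\cO_M)+h^1(T_M)+h^0(\cO_M)=b_2(M),\]
and Theorem \ref{thm:Main} applies. \qed

\subsection{Proof of Corollary \ref{cor:Fixed}}

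Replacing $G$ by a Schur covering group does not change $N^G$. The equivariant category $D^b(S)_G$ is a CY2 category \cite{BO}. By \cite[Thm.\ 1.2]{BO}, a union of moduli spaces of stable objects in it is a $\Hom(G,\C^*)$-torsor over $N^G$. A simply connected component of $N^G$ is therefore isomorphic to a complete moduli space in $D^b(S)_G$. If it has dimension two, it is a simply connected symplectic surface, hence a $K3$ surface. Otherwise we apply Theorem \ref{thm:Main}. \qed

\appendix
\section{Hyperk\"ahler Manifolds and Lagrangian Fibrations}\label{sec:App}

This appendix collects the results used above. By \emph{hyperk\"ahler} we mean compact, K\"ahler and simply connected, with $H^{2,0}$ spanned by a symplectic form. Unless stated otherwise, $X$ is such a manifold, of dimension $2n$.

\smallskip\noindent\textbf{(A1)} A compact K\"ahler holomorphic symplectic manifold is hyperk\"ahler if its symplectic form generates the algebra $H^{*,0}$ \cite[Prop.\ A.1]{HN}. If $\alpha\in H^{4j}(X)$ remains of type $(2j,2j)$ on all deformations, then $\int\alpha\gamma^{2n-2j}$ is a constant multiple of $q(\gamma)^{n-j}$. These are the Fujiki relations \cite{Huy}.

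\smallskip\noindent\textbf{(A2)} The period map is surjective on each component of the marked moduli space, and birational hyperk\"ahler manifolds are deformation equivalent \cite{Huy}. A class in the positive cone is K\"ahler if and only if it is positive on all rational curves \cite{Bou}.

\smallskip\noindent\textbf{(A3)} Some power of any non-trivial nef line bundle with $q=0$ defines a Lagrangian fibration on $X$ (\cite[Thm.\ 1.2]{EM}, \cite{OAa}).

\smallskip\noindent\textbf{(A4)} Let $\pi:X\to B$ be a Lagrangian fibration. It is equidimensional with Lagrangian fibers \cite{Mat00}. It deforms locally over the locus where the pullback of an ample class remains of type $(1,1)$, and restriction of $H^2(X,\Q)$ to a smooth fiber has rank one \cite{Mat16}. The period map of the fibers is constant or generically finite \cite{Bak}, and its derivative is a symmetric cubic form on $T_B$ \cite{DM}. If $X$ is projective, then $B\cong\PP^n$ \cite{OAb}. For a prime divisor $D\subset\PP^n$, the divisor $\pi^*D$ is not of the form $mD'$ with $m>1$ \cite{Kim,KOS}.

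\smallskip\noindent\textbf{(A5)} Let $M$ be hyperk\"ahler. Let $E$ be a twisted reflexive sheaf on $M\times M$ which is stable for $\omega_1+\omega_2$, for all K\"ahler classes $\omega$. Assume that $c_2(\mathcal End\,E)$ remains of Hodge type on the squares of all deformations of $M$. Let $X$ be such a deformation, with a K\"ahler class $\omega'$ orthogonal to no non-zero element of $\Pic(X)$. Then $M$ is joined to $X$ by a generic twistor path ending with the twistor line of $\omega'$. Along this path, $\mathcal End\,E$ deforms to a reflexive sheaf of algebras on $X\times X$ which is polystable for $\omega_1'+\omega_2'$. Where $E$ is locally free, the underlying smooth bundle of algebras is unchanged. This is due to Verbitsky \cite[Thm.\ 3.19]{Ver} and Markman \cite[Sec.\ 6, especially Props.\ 6.6 and 6.17]{Mar20}.

\smallskip\noindent\textbf{(A6)} On a polarized Abelian variety $(A,H)$ of dimension $g$, a semistable vector bundle with $c_1=0$ and $\ch_2\cdot H^{g-2}=0$ is an iterated extension of line bundles in $\Pic^0(A)$ \cite[Thm.\ 2]{Sim}. If $A$ is simple and $H$ is principal, then an effective $1$-cycle of class $H^{g-1}/(g-1)!$ is a smooth curve of genus $g$, embedded in its Jacobian $(A,H)$ by an Abel-Jacobi map \cite{Ran}.

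\smallskip\noindent\textbf{(A7)} Let $N$ be a moduli space of semistable sheaves on a twisted $K3$ surface, with $v^2>0$ and generic stability. It is a normal irreducible projective variety of dimension $v^2+2$, and is deformation equivalent to a Hilbert scheme of points if $v$ is primitive \cite{Yos06,KLS,BM}. It is \'etale locally a quiver variety \cite{Dav}. Consequently it has symplectic singularities, and is singular if $v$ is not primitive \cite{BeS}. Finally, let $N'$ be a projective $\Q$-factorial terminal variety with trivial canonical class, birational to a projective hyperk\"ahler manifold $X$. Then $N'$ is connected to $X$ by flops \cite{Kaw}, and is smooth \cite{Nam}.

\end{document}
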